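# Renormalized energy between vortices at positive temperature on 2-dimensional Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ignat and Jerrard identified the renormalized energy $W$ that locates the vortices of Ginzburg–Landau ground states on a closed surface. We study the Gibbs measure of this energy, that is, the Kosterlitz–Thouless gas of hard-core vortices, at a fixed inverse temperature $\beta$ and a fixed small fugacity, as the core size $\varepsilon$ tends to $0$. For every $\beta>2/\pi$, every closed oriented surface and every line bundle of degree $\pm n$, we prove that exactly $n$ vortices remain unpaired. Their law converges to the Gibbs measure of the same function $W$, with its curvature term and its flux lattice, at a renormalized inverse temperature $\beta_*<\beta$ that does not depend on the surface. We determine their free energy up to $o(1)$. Its leading term is the Kosterlitz–Thouless energy–entropy balance $n(\pi\beta_*-2)|\log\varepsilon|$. The threshold $2/\pi$ is optimal.

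## 1. Introduction

A unit vector field on a closed surface of genus different from $1$ has singularities. At zero temperature there are as few as the topology allows, and they minimize a renormalized energy. At positive temperature they are immersed in a gas of thermally created vortices. We determine what remains of the zero-temperature description in that situation.

### 1.1. Vortices

Let $(S,g)$ be a closed connected oriented surface and $E$ a Hermitian line bundle on $S$ with a smooth metric connection $D$. The main example is $TS$ with the Levi-Civita connection. We write $\mathcal O$ for the trivial bundle with the trivial connection. The current of a section $u$ is $\mathbf j(u)=(Du,iu)$. The curvature $\kappa$ is defined by $d\mathbf j(u)=-\kappa\,\mathrm{vol}_g$ for local unit sections. We put
$$\rho=\frac{\kappa\,\mathrm{vol}_g}{2\pi},\qquad \chi=\int_S\rho\in\mathbb Z,\qquad n=|\chi|.$$

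Take distinct points $a_1,\dots,a_N$ and indices $d_k=\pm1$ with $\sum d_k=\chi$. Let $\mathbf q=\sum d_k\delta_{a_k}$ and $\psi=2\pi G(\mathbf q-\rho)$, where $G$ is the mean-zero Green's function of $-\Delta$. A canonical harmonic section is a unit section with $d\mathbf j=2\pi(\mathbf q-\rho)$ and $d^*\mathbf j=0$. By [IJ, Theorem 2.1], the currents of these sections are exactly
$$\mathbf j=d^*(\psi\,\mathrm{vol}_g)+\Phi,\qquad \Phi\in\mathcal L(a;d).$$
Here $\mathcal L(a;d)$ is a translate of the lattice $\Lambda$ of harmonic $1$-forms with periods in $2\pi\mathbb Z$.

The renormalized energy $W(a,d,\Phi)$ is the limit as $r\to0$ of $\frac12\int_{S\setminus\cup B_r(a_k)}|\mathbf j|^2+\pi N\log r$. With $H=G+\frac1{2\pi}\log\operatorname{dist}$ near the diagonal, [IJ, Proposition 2.4] reads
$$W=2\pi^2\Big[\sum_{k\ne l}d_kd_lG(a_k,a_l)+\sum_kH(a_k,a_k)-2\langle\mathbf q,G\rho\rangle+\langle\rho,G\rho\rangle\Big]+\frac12\|\Phi\|^2. \tag{1.1}$$
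Both results are stated in [IJ] for $TS$. Their proofs use only local frames and the curvature identity, and apply to any $E$.

If $\alpha$ is a smooth coclosed $1$-form, let $E^\alpha$ be the same bundle with the connection $D-i\alpha$. It has the same canonical harmonic sections, with currents $\mathbf j-\alpha$. Hence
$$W^\alpha=W-\langle\mathbf j,\alpha\rangle+\tfrac12\|\alpha\|^2. \tag{1.2}$$

### 1.2. The model

By [IJ, Theorem 2.5], the optimal Ginzburg–Landau energy of a configuration $(a,d,\Phi)$ is $W+N(\pi|\log\varepsilon|+\iota_F)+o(1)$, where the core energy $\iota_F$ depends on the potential $F$. We use this expression as a Hamiltonian and keep the vortices at distance greater than $\varepsilon$. With the fugacity $z=e^{-\beta\iota_F}$, the partition function is
$$Z_\varepsilon(E)=\sum_{N\ge0}\frac{z^N}{N!}\sum_{\substack{d\in\{\pm1\}^N\\ \sum d_k=\chi}}\ \int_{\operatorname{dist}(a_k,a_l)>\varepsilon}\ \sum_{\Phi\in\mathcal L(a;d)}e^{-\beta[W(a,d,\Phi)+N\pi|\log\varepsilon|]}\,\frac{da}{\varepsilon^{2N}}. \tag{1.3}$$
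We write $\mathbb P_\varepsilon$ for the associated probability measure. This is the vortex gas of [KT], placed on a surface.

We will take $z$ small. Excluding distances up to $R\varepsilon$ instead of $\varepsilon$ amounts to replacing $(\varepsilon,z)$ by $(R\varepsilon,R^{2-\pi\beta}z)$. So for $\beta>2/\pi$ our results cover every potential $F$, provided the exclusion distance is a large multiple of the core size.

### 1.3. Aim

We let $\varepsilon\to0$ with $\beta$ and $z$ fixed. A dipole of size $\varepsilon$ has bounded energy and can be created at about $\varepsilon^{-2}$ places, so no finite number of terms dominates (1.3). Our aim is nevertheless to compare (1.3) with the finite-dimensional integral
$$\mathcal Z_\beta(E)=\frac1{n!}\int_{S^n}\sum_{\Phi\in\mathcal L(a;d)}e^{-\beta W(a,d,\Phi)}\,da,\qquad d_1=\dots=d_n=\operatorname{sign}\chi .$$

## 2. Main results

### 2.1. The free energy

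**Theorem 2.1.** *For every $\beta>2/\pi$ there is $z_0>0$ with the following property. For $0<z<z_0$ there are $\beta_*\in(2/\pi,\beta)$ and $z_*>0$, depending only on $\beta$ and $z$, such that for every $S$ and every $E$,*
$$\frac{Z_\varepsilon(E)}{Z_\varepsilon(\mathcal O)}=(1+o(1))\,\big(z_*\,\varepsilon^{\pi\beta_*-2}\big)^n\,\frac{\mathcal Z_{\beta_*}(E)}{\mathcal Z_{\beta_*}(\mathcal O)}\qquad\text{as }\varepsilon\to0. \tag{2.1}$$
*Moreover, as $z\to0$,*
$$\frac1{\beta_*}=\frac1\beta+\frac{2\pi^3z^2}{\pi\beta-2}+o(z^2),\qquad z_*=z+O(z^2). \tag{2.2}$$

Keeping only the terms $N=n$ in $Z_\varepsilon(E)$ and $N=0$ in $Z_\varepsilon(\mathcal O)$ would give (2.1) with $(\beta,z)$ in place of $(\beta_*,z_*)$. Thus the thermal vortices change these two numbers and nothing else. Formula (2.2) is the dielectric constant predicted in [KT, K].

**Proposition 2.2.** *Let $\beta<2/\pi$, let $z$ be small, and let $S$ be any surface. There are no $\beta_*,z_*>0$ for which (2.1) holds for all $E$.*

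### 2.2. The unpaired vortices

Let $\mathbb P_*$ be the probability measure on $(a_1,\dots,a_n,\Phi)$ with density proportional to $e^{-\beta_*W}$. We denote the current by $\mathbf j_\varepsilon$ under $\mathbb P_\varepsilon$ and by $\mathbf j_*$ under $\mathbb P_*$.

**Theorem 2.3.** *In the setting of Theorem 2.1,*
$$\mathbf j_\varepsilon\ \longrightarrow\ \frac{\beta_*}{\beta}\,\mathbf j_*+\frac{\sqrt{\beta-\beta_*}}{\beta}\,\mathbf w,$$
*where $\mathbf w$ is an independent white noise on coclosed $1$-forms. The convergence holds in law and with all exponential moments, after testing against any finite family of smooth $1$-forms.*

The $n$ limiting points can be read off from the microscopic configuration. Let $\mathcal N_t$ be a maximal $t$-separated subset of $S$, and put
$$V_{\varepsilon,t}=\big\{x\in\mathcal N_t:\ |e^{t^2\Delta}\psi(x)|>\tfrac12|\log t|\big\}.$$

**Corollary 2.4.** *If $z_0(\beta)$ is small enough, then as $\varepsilon\to0$ and then $t\to0$, the set $V_{\varepsilon,t}$ converges in law, for the Hausdorff distance, to $\{a_1,\dots,a_n\}$ under $\mathbb P_*$. If $n=0$, it is empty with probability tending to $1$.*

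For example, on the round sphere the $2k$ unpaired vortices of $TS^{\otimes k}$ have density proportional to $\prod_{l<m}|a_l-a_m|^{2\pi\beta_*}$. They form a one-component plasma.

These results concern the vortex gas (1.3). We do not treat the critical line, the lattice XY model, or the Gibbs measure of the full Ginzburg–Landau functional.

*Outline of the article.* Sections 3 and 4 discuss the context and earlier work, and Section 5 collects background. Section 6 writes (1.3) as a Gaussian integral. Section 7 constructs a renormalization map, which is iterated in the plane in Section 8 and on the surface in Section 9. Sections 10 and 11 complete the proofs.

## 3. Motivation

### 3.1. Ordered films

Nematic and hexatic shells are described by sections of powers of $TS$. Their defects interact with one another and with the Gauss curvature [LP, VT], and they are observed at positive temperature. The vortex gas on a surface and its sine-Gordon form were studied non-rigorously in [PL]. Theorem 2.1 justifies, within this model, the use of the zero-temperature interaction with a renormalized stiffness. Coulomb integrals of the same type as $\mathcal Z_\beta$, with a sum over winding sectors, also appear in compactified imaginary Liouville theory [GKR].

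### 3.2. Energy and entropy

Kosterlitz and Thouless found their transition by comparing the energy $\pi|\log\varepsilon|$ of one vortex with its entropy $2|\log\varepsilon|$. Their argument treats the other vortices as a dielectric medium. A bundle of nonzero degree forces unpaired vortices into the system, and (2.1) turns the argument into an exact asymptotic formula. Its constant term plays the role that $\min W$ plays in [BBH, IJ].

## 4. Challenges

The dipole phase of the lattice Coulomb gas was established by Fröhlich and Spencer [FS]. The renormalization group of Brydges and Yau [BY, Br] was applied to it by Dimock and Hurd [DH] and by Falco [F1, F2], who reached the critical line and the correlations of fractional charges. Gaussian limits for height functions and spin fields on planar lattices are proved in [BPR, OAI], and sharp two-point asymptotics for the Villain model in [PW]. Boursier and Serfaty [BoS] analyze the formation of multipoles in the canonical continuum plasma. To our knowledge, these works concern flat geometry and do not identify the law or the free energy of unpaired integer charges.

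Two difficulties are specific to our problem. First, the ratio (2.1) vanishes like a power of $\varepsilon$, so a Gaussian scaling limit does not see it. It is carried by the $n$-th power of an irrelevant coupling, which may be far smaller than the usual remainders. We follow each charge sector at its own order of magnitude (Section 9.3).

Second, a surface has no translations, which are normally used to extract and tune the marginal term. We extract nothing. Our coordinates are the Möbius transforms of normalized partition functions of subsets of $S$. These are intrinsic, so they can be compared directly with the plane on a fixed fraction of the scales. On the remaining scales a crude bound suffices.

Several tools are borrowed. Finite range covariances from the wave equation come from [Ba], and polymer norms and small sets from [BY, Br]. The complex shift of charged terms goes back to [MS, DH]. The regulators defined by Gaussian convolution follow [ABKM], and the shooting argument follows [BlS].

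## 5. Notation and background

### 5.1. Scales and blocks

We work on $M=(S,\varepsilon^{-2}g)$, where the exclusion distance is $1$. This rescaling leaves $G$, $\rho$ and the $L^2$ norm of $1$-forms unchanged. It replaces $H$ by $H_M=H+\frac1{2\pi}|\log\varepsilon|$. Put $b=4\pi^2\beta$.

We choose parameters in the order $h,\delta,L,A_0,z_0$, all depending only on $\beta$. Then we take $r$ small depending on $S$ and $E$, and finally $\varepsilon$ small. Constants $C,c$ depend only on $\beta$, and $C_L$ may also depend on $L$. Constants $C_S$ and $O_S(\cdot)$ may depend on all the data except $\varepsilon$ and the scale.

Here $L$ is a large integer. Let $\ell_j=L^j$ and define $J$ by $r/L<\varepsilon\ell_J\le r$. For small $r$, balls of radius $O(\ell_J)$ in $M$ are, after scaling to unit size, as close to Euclidean as we wish in any fixed $C^k$ norm.

Every closed surface has a triangulation of bounded valence that is bi-Lipschitz to a complex of congruent equilateral triangles, with absolute constants (see [BDG]). By regular subdivision we obtain decompositions of $M$ into closed *$j$-blocks*, $0\le j\le J$, with the following properties and absolute constants.

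- Each $j$-block is bi-Lipschitz to an equilateral triangle of side $\ell_j$ and touches boundedly many others. Disjoint $j$-blocks are at distance greater than $3\ell_j$.
- Each $(j+1)$-block consists of $L^2$ $j$-blocks, of which $O(L)$ lie within distance $O(\ell_j)$ of its boundary.

In the plane we use nested grids of squares of side $4\ell_j$, and $J=\infty$.

A *$j$-polymer* $X$ is a finite union of $j$-blocks, and $|X|$ is their number. The smallest $(j+1)$-polymer containing $X$ is $\overline X$. A connected $X$ is covered by $1+2|X|/L$ connected sets of at most $L$ blocks, as one sees by walking around a spanning tree. So for an absolute $m_0$ and large $L$,
$$|\overline X|\le m_0+|X|/4 . \tag{5.1}$$
A connected $X$ is *small* if $|X|\le4m_0$, and *large* otherwise. In the latter case $|\overline X|\le|X|/2$. Given $U$, at most $CL^2$ small $X$ satisfy $\overline X=U$, and at most $CL$ do if $|U|\ge2$.

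The *Möbius transform* of a set function $F$ is $K(X)=\sum_{Y\subset X}(-1)^{|X|-|Y|}F(Y)$, so that $F(X)=\sum_{Y\subset X}K(Y)$. If $F$ is multiplicative over connected components, with $F(\emptyset)=1$, then so is $K$. Functions of connected polymers are always extended multiplicatively.

### 5.2. Functions of the Laplacian

Let $\xi=\sqrt{-\Delta}$ on $M$. An even function has *type $R$* if its Fourier transform is supported in $[-R,R]$. Fix an even Schwartz function $m\ge0$ of type $1$ with $\int_0^\infty tm(t)\,dt=1$, and put
$$p(\xi)=\int_{|\xi|}^\infty tm(t)\,dt .$$
Then $p$ is Schwartz, has type $1$, and decreases from $1$ to $0$ on $[0,\infty)$.

**Lemma 5.1.**

1. *If $F$ has type $R$, the kernel of $F(\xi)$ vanishes at distances greater than $R$.*
2. *For $t\ge1/\ell_J$ and $k,l\le4$, the kernel of $F(\xi)\mathbf 1_{\xi\le t}$ satisfies $|\nabla_x^k\nabla_{x'}^l\,\cdot\,|\le Ct^{2+k+l}\sup|F|$.*
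3. *Let $F$ have type $R\ge1$. Suppose that on a coordinate disc of radius $4R$ the metric is within $\tau\le c$ of the Euclidean one in $C^{k_0}$. Then on the disc of radius $R$ the kernel of $F(\xi)$ differs in $C^8$ from the Euclidean kernel by at most $C\tau R^{k_0}\int(1+|t|)^{k_0}|F(t)|\,dt$. Here $k_0$ is absolute.*

*Proof.* These facts are standard; compare [CGT]. The first is finite propagation for $\cos t\xi$. The second follows from elliptic estimates on balls of radius $1/t$.

For the third, finite propagation lets us cut off the perturbation and work on $\mathbb R^2$. By Duhamel's formula, the two operators $\cos t\xi$ differ by $O(\tau t^2)$ from $H^{k+2}$ to $H^k$. Write $F(\xi)=(1-\Delta)^{-l}F_l(\xi)(1-\Delta)^{-l}$ with $l$ large and fixed. The function $F_l$ still has type $R$, so $F_l(\xi)$ is an integral of $\cos t\xi$ over $|t|\le R$. The resolvent identity handles the outer factors, and Sobolev embedding gives the claim. ∎

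Apply point 3 after scaling lengths by $1/t$. For $t\le\ell_J$, the kernel of $t^2m(t\xi)$ equals the Euclidean kernel at the same distance up to $O_S(\varepsilon^2t^2)$. The Euclidean kernel equals $\frac1{2\pi}$ on the diagonal. We also have
$$\frac{p(t_1\xi)-p(t_2\xi)}{\xi^2}=\int_{t_1}^{t_2}t^2m(t\xi)\,\frac{dt}t . \tag{5.2}$$
In particular, the kernel $k$ of $(1-p(\xi))/\xi^2$ has range $1$, the function $k+\frac1{2\pi}\log\operatorname{dist}$ is bounded at distances at most $1$, and
$$\lim_{x'\to x}\Big[k(x,x')+\frac1{2\pi}\log\operatorname{dist}(x,x')\Big]=k_*+O_S(\varepsilon^2) \tag{5.3}$$
for an absolute constant $k_*$.

### 5.3. Hard discs

For a complex activity $u$ on a bounded set and a symmetric weight $0\le w\le1$ that equals $1$ at distances greater than $2$, let
$$\Xi[u,w]=\sum_N\frac1{N!}\int\prod_ku(x_k)\prod_{k<l}w(x_k,x_l)\,dx .$$
If $\sup|u|\le u_0$, an absolute constant, the Mayer expansion gives $\Xi\neq0$ and $|\Xi[w(x,\cdot)u,w]/\Xi[u,w]|\le C$ ([Ru, Section 4.2], [Ue]). The derivatives of $\log\Xi$ in $u$ and $w$ are expressed through such ratios. Therefore
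$$|\log\Xi[u,w]-\log\Xi[u',w']|\le C\big(\|u-u'\|_{L^1}+\|w-w'\|_{L^1}\big), \tag{5.4}$$
and $\Xi>0$ for real $u$.

## 6. The sine-Gordon representation. Proof of Proposition 2.2

For $\eta\in\Lambda$ fix $\theta_\eta:S\to\mathbb R/2\pi\mathbb Z$ with $d\theta_\eta=\eta$.

**Lemma 6.1.** *There are numbers $\varpi(\eta)$ of modulus $1$, independent of $(N,a,d)$ and of $\beta$, and equal to $1$ for $E=\mathcal O$, such that*
$$\sum_{\Phi\in\mathcal L(a;d)}e^{-\beta\|\Phi\|^2/2}=c_\beta\sum_{\eta\in\Lambda}\varpi(\eta)\,e^{-\|\eta\|^2/2b+i\langle\mathbf q,\theta_\eta\rangle}.$$
*The constant $c_\beta>0$ does not depend on $E$.*

*Proof.* By Poincaré duality, the lattice of forms whose scalar products with $\Lambda$ lie in $2\pi\mathbb Z$ is $\frac1{2\pi}\star\Lambda$. Poisson summation gives the formula with the phases $\exp(\frac i{2\pi}\int\Phi\wedge\eta)$, for any $\Phi\in\mathcal L(a;d)$. Since $\star\eta$ is harmonic, $\int\Phi\wedge\eta=\int\mathbf j\wedge\eta$.

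Let $u,u'$ be canonical sections of two configurations. The circle-valued map $u/u'$ has current $\mathbf j-\mathbf j'$. A regular level set of this map, suitably oriented, is a chain $\Sigma$ with boundary $\mathbf q-\mathbf q'$. Off $\Sigma$ the map has a phase with values in an interval of length $2\pi$. Stokes' theorem gives
$$\frac1{2\pi}\int(\mathbf j-\mathbf j')\wedge\eta=\int_\Sigma\eta\equiv\langle\mathbf q-\mathbf q',\theta_\eta\rangle\pmod{2\pi}.$$
So $\varpi(\eta)=\exp(\frac i{2\pi}\int\Phi\wedge\eta-i\langle\mathbf q,\theta_\eta\rangle)$ does not depend on the configuration. For $\mathcal O$, evaluate it on a constant section. ∎

A *field* is a smooth map $\varphi:M\to\mathbb C/2\pi\mathbb Z$. The component of *charge* $q$ of a functional $F$ is
$$F^{(q)}(\varphi)=\frac1{2\pi}\int_0^{2\pi}F(\varphi+c)e^{-iqc}\,dc .$$
For $q\ge1$ we put $F^{\ge q}=F-\sum_{|l|<q}F^{(l)}$.

Let $G_p=p(\xi)/\xi^2$ on mean-zero functions. Then $G-G_p-k$ is a constant of size $O_S(\varepsilon^2)$. On hard-core configurations $k$ contributes only through (5.3). Accordingly, let $z(x)$ be $z$ times the exponential of $-b/2$ times the left side of (5.3). Thus
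$$z(x)=\tilde z\,(1+O_S(\varepsilon^2)),\qquad \tilde z=ze^{-bk_*/2}.$$
Put $\Xi(X,\varphi)=\Xi[2z(\cdot)\mathbf 1_X\cos\varphi,\mathbf 1_{\operatorname{dist}>1}]$ and $f=bG\rho$. Let $\zeta'$ be the centered Gaussian field with covariance $bG_p$. By (1.1), Lemma 6.1 and $\mathbb Ee^{i\langle\mathbf q,\zeta'\rangle}=e^{-b\langle\mathbf q,G_p\mathbf q\rangle/2}$,
$$Z_\varepsilon(E)=(1+o(1))\,c_\beta\, e^{-\frac b2\langle\rho,G\rho\rangle}\sum_\eta\varpi(\eta)e^{-\|\eta\|^2/2b}\ \mathbb E\,\Xi^{(\chi)}(M,\zeta'+\theta_\eta-if). \tag{6.1}$$

We will repeatedly use the Cameron–Martin formula with an imaginary shift. If $\zeta$ has covariance $\Gamma$, and $F$ is holomorphic with suitable integrability on the strip swept by the shift, then
$$\mathbb EF(\zeta-i\Gamma\rho)=e^{\frac12\langle\rho,\Gamma\rho\rangle}\,\mathbb E\big[F(\zeta)e^{-i\langle\rho,\zeta\rangle}\big]. \tag{6.2}$$
This holds for any finite measure in place of $\rho$.

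*Proof of Proposition 2.2.* We have $f=bG_p\rho+O_S(\varepsilon^2)$ uniformly, and $M$ has area $O_S(\varepsilon^{-2})$. By (6.2) and (5.4), the expectation in (6.1) is at most $C_S\,\mathbb E\,\Xi^{(0)}(M,\zeta'+\theta_\eta)$ in modulus. Hence $Z_\varepsilon(E)\le C_SZ_\varepsilon(\mathcal O)$, and (2.1) with $n\geq1$ forces $\beta_*\ge2/\pi$.

Now take a coexact $\alpha\neq0$. By (1.2), Jensen's inequality and the symmetry $\mathbf j\mapsto-\mathbf j$, we have $Z_\varepsilon(\mathcal O^\alpha)/Z_\varepsilon(\mathcal O)\ge e^{-\beta\|\alpha\|^2/2}$. By (2.1) the limit is $e^{-\beta_*\|\alpha\|^2/2}$. So $\beta_*\le\beta<2/\pi$, a contradiction. ∎

From now on $\beta>2/\pi$. For a small real parameter $s$, put
$$b_*=\frac b{1+sb}=4\pi^2\beta_*,\qquad \mathcal C=\frac{b\,p(\xi)}{\xi^2(1+sb\,p(\xi))},\qquad Z_0(X,\varphi)=e^{\frac s2\int_X\nabla\varphi\cdot\nabla\varphi}\,\Xi(X,\varphi).$$
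Let $\nu=\min\{\frac12,\frac{\pi\beta-2}2\}$. We keep $s$ so small that $|sb|\le\frac12$ and $2+\nu\le\pi\beta_*\le2\pi\beta$. Set
$$\gamma=L^{-\nu},\qquad \mu=L^{2-\pi\beta_*}\le\gamma .$$

Let $\zeta$ be the mean-zero field with covariance $\mathcal C$, and let $\tilde f=(1+sbp(\xi))^{-1}f$. Weighting the law of $\zeta$ by $e^{\frac s2\|\nabla\zeta\|^2}$ gives a multiple $\mathcal N$ of the law of $\zeta'$. Expanding the square and using (6.2), we get
$$\mathbb EZ_0^{(\chi)}(M,\zeta+\theta_\eta-i\tilde f)=\mathcal N e^{\frac s2\|\eta\|^2-\frac s2\langle\nabla\tilde f,\nabla f\rangle}\,\mathbb E\,\Xi^{(\chi)}(M,\zeta'+\theta_\eta-if).$$
As $\varepsilon\to0$, $\tilde f\to b_*G\rho$ in $H^2(S)$. Since $b(1-sb_*)=b_*$, formula (6.1) becomes
$$Z_\varepsilon(E)=(1+o(1))\frac{c_\beta}{\mathcal N}\,e^{-\frac{b_*}2\langle\rho,G\rho\rangle}\sum_\eta\varpi(\eta)e^{-\|\eta\|^2/2b_*}\ \mathbb EZ_0^{(\chi)}(M,\zeta+\theta_\eta-i\tilde f). \tag{6.3}$$

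## 7. One step of renormalization

This section applies both to $M$ and to the plane, where $z(x)\equiv\tilde z$.

### 7.1. Covariances

Put $\mathcal C_0=0$ and, for $1\le j\le J$,
$$\mathcal C_j=\mathcal C\cdot\big(1-p(\ell_j\xi)\big)\big(1-(sb\,p(\xi))^{2\ell_j}\big),\qquad\Gamma_j=\mathcal C_j-\mathcal C_{j-1}\ge0 .$$
On $M$, let $\Gamma_{J+1}=\mathcal C-\mathcal C_J$ on mean-zero functions. Let $\zeta_j$ be independent centered Gaussian fields with covariances $\Gamma_j$, and let $\zeta_{\le j}=\zeta_1+\dots+\zeta_j$.

The function $\mathcal C_j$ is $(1-p(\ell_j\xi))/\xi^2$ times a polynomial of degree $2\ell_j$ in $p$. So $\mathcal C_j$ and $\Gamma_j$ have range $3\ell_j$. Moreover,
$$\Gamma_{j+1}\le C\xi^{-2}(1+\ell_j\xi)^{-20},\qquad \mathcal C_{j}\le C\ell_{j}^2,\qquad \xi^2\mathcal C\le2b. \tag{7.1}$$
For $j<J$, $k,l\le4$ and $k+l\ge1$, we claim
$$|\nabla_x^k\nabla_{x'}^l\Gamma_{j+1}|\le C\ell_j^{-k-l},\qquad \Gamma_{j+1}(x,x)=2\pi\beta_*\log L+O(1). \tag{7.2}$$
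The first bound follows by summing Lemma 5.1(2) over dyadic frequencies $t\ge1/\ell_{j+1}$. For the second, $\mathcal C_j-b_*(p(\xi)-p(\ell_j\xi))/\xi^2$ is bounded by $C(1+\xi)^{-20}$, so its kernel is bounded. Then use (5.2).

### 7.2. Regulators and norms

For a bounded set $X$ and a closed $1$-form $\omega$, put
$$P'_j(X,\omega)=\sum_{k=1}^3\ell_j^{2k}\int_X|\nabla^k\omega|^2,\qquad P_j(X,\omega)=\int_X|\omega|^2+P_j'(X,\omega).$$
For real $\omega$, define quadratic forms by $Q_0=\delta P_0$ and
$$Q_j^+(X,\omega)=\sup_v\Big\{Q_j(X,\omega+dv)-\tfrac12\|\Gamma_{j+1}^{-1/2}v\|^2\Big\},\qquad Q_{j+1}=Q_j^++\delta P'_{j+1}.$$
They increase with $X$, and $Q_j\ge\delta P_j$.

**Lemma 7.1.** *If $\delta$ is small, then $Q_j^+\le4\delta P_j$, and $Q_j$ is additive over sets at distance greater than $3\ell_j$. For $j<J$ and a $j$-polymer $X$,*
$$\mathbb Ee^{Q_j(X,\omega+d\zeta_{j+1})}\le2^{|X|}e^{Q_j^+(X,\omega)}. \tag{7.3}$$
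*For $j=J$ the same holds with $C_S$ in place of $2^{|X|}$.*

*Proof.* Write $|v_i|_*=\|\Gamma_i^{-1/2}v_i\|$. Unwinding the definition, $Q_j^+(X,\omega)$ is the supremum over $v_1,\dots,v_{j+1}$ of
$$\delta\int_X\Big|\omega+\sum_idv_i\Big|^2+\delta\sum_{k=0}^jP_k'\Big(X,\omega+\sum_{i>k}dv_i\Big)-\frac12\sum_i|v_i|_*^2 .$$
By (7.1), $\|\sum dv_i\|^2\le C\sum|v_i|_*^2$. The elliptic estimate $\|\nabla^ldv\|\le C\|(\xi+\ell_J^{-1})^l\xi v\|$ and (7.1) give
$$P_k'(M,dv_i)^{1/2}\le CL^{k+1-i}|v_i|_*\qquad(i>k).$$
By Young's inequality for convolutions, the expression above is at most $4\delta P_j(X,\omega)-\frac14\sum|v_i|_*^2$ for small $\delta$.

This proves $Q_j^+\le4\delta P_j$. Taking $\omega=0$, it also gives $Q_j(X,dv_{j+1})\le\frac14|v_{j+1}|_*^2$. So the Gaussian integral in (7.3) converges and equals $e^{Q_j^+(X,\omega)}\,\mathbb Ee^{Q_j(X,d\zeta_{j+1})}$. Since $(1-t)^{-1/2}\le e^t$ for $0\le t\le\frac12$, the last factor is at most
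$$\exp\big(2\mathbb EQ_j(X,d\zeta_{j+1})\big)\le\exp\big(8\delta\,\mathbb EP_j(X,d\zeta_{j+1})\big).$$
For $j<J$ this is at most $e^{C\delta|X|}$ by (7.2). For $j=J$ it is bounded by (7.1) and Weyl's law on $S$. Additivity follows by induction from the exact formula, because $\zeta_{j+1}$ is independent on sets at distance greater than $3\ell_{j+1}$. ∎

For a function $v$ put
$$|v|_{j,X}=\max_{B\subset X}\Big(\sup_B|v|+P_j(B,dv)^{1/2}\Big),$$
where $B$ runs over $j$-blocks. By (7.2) we can fix $h\ge4$ such that
$$|\Gamma_{j+1}(\cdot,x)-\Gamma_{j+1}(x,x)|_{j,X}\le h/2\quad\text{for small }X\ni x. \tag{7.4}$$
The *strip* of $X$ is the set of fields with $|\operatorname{Im}\varphi|_{j,X}<h$. It contains the strip of $\overline X$ at scale $j+1$.

Consider families $K=(K(X,\varphi))$ indexed by nonempty connected $j$-polymers. We require $K(X,\cdot)$ to depend only on $\varphi|_X$, and to be continuous and holomorphic on the strip. For $A\ge A_0$ let
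$$\|K\|_A=\sup_X\ \sup_{\varphi\text{ in the strip}}A^{|X|-1}\,|K(X,\varphi)|\,e^{-Q_j(X,\operatorname{Re}d\varphi)} .$$
The projections on a fixed charge do not increase this norm.

Our coordinates are the following:
$$Z_j(X,\varphi)=\mathbb EZ_0(X,\varphi+\zeta_{\le j}),\qquad K_j=\text{the Möbius transform, on $j$-polymers, of }\ \frac{Z_j(X,\varphi)}{Z_j(X,0)} .$$
The denominators are positive by Section 5.3. The family $K_j$ is multiplicative, even in $\varphi$, and real on real fields. It vanishes at $\varphi=0$ when $X\ne\emptyset$.

To bound $K_0$, let $s$ and $z$ take independent complex values on each block. If these are at most $c$ in modulus, (5.4) gives $|Z_0(X,\varphi)/Z_0(X,0)|\le2^{|X|}e^{Q_0}$. So $|K_0(X,\varphi)|\le3^{|X|}e^{Q_0}$. Also $K_0(X,\cdot)$ vanishes if both parameters vanish on one block of $X$. The Schwarz lemma yields
$$|K_0(X,\varphi)|\le\big(C(|s|+|z|)\big)^{|X|}e^{Q_0(X,\operatorname{Re}d\varphi)}. \tag{7.5}$$

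### 7.3. The renormalization map

In the rest of this section $j<J$ and $\zeta$ stands for $\zeta_{j+1}$. Put
$$\mathcal TK(U,\varphi)=\sum_{X\text{ connected},\ \overline X=U}\mathbb EK(X,\varphi+\zeta),\qquad \mathcal T'K=\mathcal TK-\mathcal TK(\cdot,0).$$
Let $\Psi(K,K')$ be the Möbius transform, on $(j+1)$-polymers, of
$$U\longmapsto\frac{\sum_{Y\subset U}\mathbb EK(Y,\varphi+\zeta)}{\sum_{Y\subset U}\mathbb EK'(Y,\zeta)},$$
where $Y$ runs over all $j$-polymers. Then $K_{j+1}=\Psi(K_j,K_j)$. For fixed $K'$ and $U$, the map $\Psi$ is polynomial in $K$, and charges add in each monomial.

**Lemma 7.2.** *If $A\ge A_0(L)$, then $\Psi$ is holomorphic on $\{\|K\|_A,\|K'\|_A<A^{-1-2m_0}\}$, and $\|\Psi\|_{2A}\le1$ there. It vanishes at the origin, where its differential is $\mathcal TK-\mathcal TK'(\cdot,0)$.*

*Proof.* The Möbius transform of the numerator is $\widetilde K(U)=\sum_{\overline Y=U}\mathbb EK(Y,\varphi+\zeta)$. If $Y$ has $k$ components, then $|U|\le m_0k+|Y|/4$ by (5.1). By Lemma 7.1, its term is at most $e^{Q_{j+1}(U)}$ times
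$$(A\|K\|_A)^k(2/A)^{|Y|}\le(A^{1+2m_0}\|K\|_A)^kA^{-2|U|}\le A^{-2|U|}.$$
Hence $|\widetilde K(U)|\le t^{|U|}e^{Q_{j+1}(U)}$ with $t=2^{L^2}A^{-2}$.

The denominator is $N(U)=\sum_{V\subset U}w(V)$, where $w$ is multiplicative and $|w(V)|\le t^{|V|}$. There is an absolute $c_0$ such that $|w(V)|\le c_0^{|V|}$ implies $|N(U)|\ge2^{-|U|}$. This is Dobrushin's criterion [Do]. To prove it, write $V^*$ for the union of the blocks touching $V$. The identity
$$N(U)=N(U\setminus B)+\sum_{B\subset V\subset U,\ V\text{ connected}}w(V)N(U\setminus V^*)$$
gives $|N(U\setminus B)|\le2|N(U)|$ by induction on $|U|$.

Now multiply $w(V)$ by $\prod_{B\subset V}\tau_B$, with $|\tau_B|\le c_0/t$. The Möbius transform $\tilde w(V)$ of $1/N$ stays bounded by $3^{|V|}$, and it vanishes if some $\tau_B$ with $B\subset V$ does. So $|\tilde w(V)|\le(3t/c_0)^{|V|}$ at $\tau=1$. Finally,
$$|\Psi(U)|=\Big|\sum_{U'\cup V=U}\widetilde K(U')\tilde w(V)\Big|\le(7t/c_0)^{|U|}e^{Q_{j+1}(U)}\le(2A)^{-|U|}e^{Q_{j+1}(U)} .$$
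The differential is read off from the same formula. ∎

By Cauchy's estimates, on half this ball $\Psi$ is Lipschitz, and its differential differs from its value at the origin by $O(\|K\|_A+\|K'\|_A)$. The constants depend only on $A$.

### 7.4. The linear part

Large polymers contribute at most $\sup_U(4^{L^2}/A)^{|U|}=4^{L^2}/A$ to the norm of $\mathcal T$. We take $A_0$ so large that this is at most $\mu/L$.

**Lemma 7.3.** *Let $K$ have charge $q$. Let $X$ be small, $x\in X$, $U=\overline X$, and let $\varphi$ lie in the strip of $U$. Let $O(\cdot)$ include the factor $\|K\|_AA^{1-|X|}e^{Q_{j+1}(U,\operatorname{Re}d\varphi)}$.*

1. *If $q=0$ and $K$ is even, let $a_X(v)$ be the quadratic Taylor term of $v\mapsto\mathbb EK(X,v\cdot\exp_x^{-1}+\zeta)$. Then $a_X(\nabla\varphi(x))=O(L^{-2})$ and*
$$\mathbb EK(X,\varphi+\zeta)-\mathbb EK(X,\zeta)=a_X(\nabla\varphi(x))+O(L^{-3}).$$
2. *If $q=\pm1$, let $c_X=\mathbb EK(X,\zeta)$. Then $c_X=O(\mu L^{-2})$ and*
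$$\mathbb EK(X,\varphi+\zeta)=c_Xe^{\pm i\varphi(x)}+O(\mu L^{-3}).$$
3. *If $q\neq0$, then $\mathbb EK(X,\varphi+\zeta)=O\big(C^{|q|}L^{-\pi\beta_*(2|q|-1)}\big)$.*

*Proof.* Put $F(v)=\mathbb EK(X,v+\zeta)$ and $\Gamma=\Gamma_{j+1}$. For $q\ge1$, shift $\zeta$ by $i\Gamma(\cdot,x)$ using (6.2), and remove the constant $i\Gamma(x,x)$ using the charge:
$$F(v)=e^{(\frac12-q)\Gamma(x,x)}\,\mathbb E\Big[e^{-i\zeta(x)}K\big(X,v+\zeta+i\Gamma(\cdot,x)-i\Gamma(x,x)\big)\Big].$$
By (7.4), this is legitimate when $|\operatorname{Im}v|_{j,X}<h/2$. Negative $q$ is symmetric. By Lemma 7.1 and (7.2),
$$|F(v)|\le Cg_q\|K\|_AA^{1-|X|}e^{4\delta P_j(X,\operatorname{Re}dv)}, \tag{7.6}$$
where $g_0=1$ and $g_q=C^{|q|}L^{-\pi\beta_*(2|q|-1)}$ for $q\ne0$.

Let $u=1+P_{j+1}(U,\operatorname{Re}d\varphi)^{1/2}$. Sobolev embedding on each block gives $\ell_{j+1}|\nabla\varphi|+\ell_{j+1}^2|\nabla^2\varphi|\le Cu$ on $U$. Lift $\varphi$ near $X$, and put $v=\varphi-\varphi(x)$ and $v_1=\nabla\varphi(x)\cdot\exp_x^{-1}$. We use these pointwise bounds for the first two derivatives, and the weights in $P_j'$ for the next two. This gives
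$$|v|_{j,X}\le Cu/L,\qquad|v-v_1|_{j,X}\le Cu/L^2,\qquad|\operatorname{Im}v|_{j,X}\le C/L .$$

Now $\mathbb EK(X,\varphi+\zeta)=e^{iq\varphi(x)}F(v)$, so (7.6) gives point 3. For point 2, expand $F$ to order zero. For point 1, expand the even function $F$ to order two, and replace $v$ by $v_1$ in the quadratic term. The Taylor remainders are bounded by Cauchy's estimate if $|v|_{j,X}\le\frac12$, and by (7.6) otherwise. In all cases the dependence on $u$ is at most $u^4e^{C\delta u^2/L^2}$. For large $L$ this is at most $Ce^{\delta P_{j+1}(U)}\le Ce^{Q_{j+1}(U)}$. ∎

We introduce a weak seminorm that involves only real affine fields:
$$[K]=\sup\big\{|\mathbb EK(X,c+v\cdot\exp_x^{-1}+\zeta)|:\ X\text{ small},\ x\in X,\ c\in\mathbb R,\ |v|\le1/\ell_j\big\}.$$

**Corollary 7.4.** *There is $C_1$, independent of $L$ and $A$, such that for even $K$,*
$$\|\mathcal T'K^{(0)}\|_A\le\min\big\{C_1\|K\|_A,\ C_1L^{-1}\|K\|_A+C_{L,A}[K]\big\}, \tag{7.7}$$
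$$\|\mathcal TK^{\ge1}\|_A\le\min\big\{C_1\mu\|K\|_A,\ C_1\mu L^{-1}\|K\|_A+C_{L,A}[K]\big\}. \tag{7.8}$$
*For any $K$ and $q\ge2$,*
$$\|\mathcal TK^{\ge q}\|_A\le\big(L^{-2}\mu^q+4^{L^2}/A\big)\|K^{\ge q}\|_A. \tag{7.9}$$

*Proof.* Sum Lemma 7.3 over the $CL^2$ small polymers, using $|U|\le|X|$. The charges of modulus at least $q\ge2$ contribute $C^q\mu^qL^{-(q-1)(2+\pi\beta_*)}\le L^{-2}\mu^q$. This proves (7.9) and the first bounds in (7.7) and (7.8).

For the second bounds, note that $|c_X|\le[K]$. Taylor's formula at $|v|=L^{-1/2}/\ell_j$ gives $\ell_j^{-2}|a_X|\le2L[K]+CL^{-1}\|K\|_AA^{1-|X|}$. ∎

## 8. The flow in the plane. Definition of $\beta_*$

Call $\Omega\subset\mathbb R^2$ *regular* if, for all $0<t\le R$, the part of $\partial\Omega$ in any disc of radius $R$ can be covered by $N_0R/t$ discs of radius $t$. We fix the absolute constant $N_0$ so that every subpolymer of a small polymer of $M$ is regular when read in normal coordinates. The whole plane is regular.

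Let $K_j^\Omega$ be defined like $K_j$, with $Z_j(X\cap\Omega,\varphi)$ in place of $Z_j(X,\varphi)$. It obeys the same recursion. In this section $A=A_0$. Define families that vanish unless $X$ is a single block $B$ by
$$T_j^\Omega(B,\varphi)=\int_{B\cap\Omega}\nabla\varphi\cdot\nabla\varphi,\qquad I_j^\Omega(B,\varphi)=e^{-\mathcal C_j(0,0)/2}\int_{B\cap\Omega}2\cos\varphi .$$
They satisfy $\|T_j^\Omega\|\le C$, $\|I_j^\Omega\|\le C\mu^j$, $\mathcal T'T_j^\Omega=T^\Omega_{j+1}$ and $\mathcal TI_j^\Omega=I^\Omega_{j+1}$.

**Proposition 8.1.** *For small $z$ there are $s=O(z^2)$ and $y=\tilde z+O(z^2)$ such that, for all $j$ and all regular $\Omega$,*
$$\|K_j^\Omega\|\le C_Lz\gamma^j,\qquad\|(K_j^\Omega)^{\ge1}-yI_j^\Omega\|\le C_Lz^2\mu^j\gamma^j .$$
*Moreover, $s/z^2\to\pi/(2\pi\beta-4)$ as $z\to0$.*

*Proof. Step 1. The recursion.* Let $|s|\le4\tilde z$. We write
$$K_j^\Omega=\sigma_jT_j^\Omega+y_jI_j^\Omega+R_j^\Omega,\qquad\sigma_0=s/2,\quad y_0=\tilde z,$$
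with $\sigma_j,y_j$ independent of $\Omega$. Put
$$r_j=\sup_\Omega\big\|(R_j^\Omega)^{(0)}-(R_j^\Omega)^{(0)}(\cdot,0)\big\|,\qquad r_j'=\sup_\Omega\big\|(R_j^\Omega)^{\ge1}\big\|.$$
By (7.5) and Cauchy's estimate, $r_0,r_0'\le C_Lz^2$. Since $K_j^\Omega$ vanishes at $\varphi=0$,
$$\sup_\Omega\|K_j^\Omega\|\le\kappa_j:=C(|\sigma_j|+|y_j|\mu^j+r_j+r_j').$$

Let $a_X$ and $c_X$ be the coefficients in Lemma 7.3 for the components of charge $0$ and $1$ of $R_j^{\mathbb R^2}$. They do not depend on the base point and are invariant under translations of the grid. For a $j$-block $B$, define
$$(\sigma_{j+1}-\sigma_j)|v|^2=\frac1{\operatorname{area}B}\sum_{X\supset B\text{ small}}\frac{a_X(v)}{|X|},\qquad y_{j+1}-y_j=\frac{e^{\mathcal C_{j+1}(0,0)/2}}{\operatorname{area}B}\sum_{X\supset B\text{ small}}\frac{c_X}{|X|}.$$
The first sum is a multiple of $|v|^2$ by the symmetries of the square. Both increments are real, because $R_j$ is real and even. By Lemma 7.3,
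$$|\sigma_{j+1}-\sigma_j|\le Cr_j,\qquad|y_{j+1}-y_j|\,\mu^j\le Cr_j'. \tag{8.1}$$

In $\mathcal TR_j^\Omega(U)$, share the term of each small $X$ equally among its blocks. Suppose $U$ is a single block and $B\subset U$ is at distance at least $C\ell_j$ from $\partial U\cup\partial\Omega$. Then the small $X\supset B$ either all miss $\Omega$ and contribute nothing, or all lie in $\Omega\cap U$, where $R_j^\Omega=R_j^{\mathbb R^2}$.

In the second case, average Lemma 7.3 over $x\in B$. Up to a constant, the share of $B$ equals the contribution of $B$ to $(\sigma_{j+1}-\sigma_j)T_{j+1}^\Omega+(y_{j+1}-y_j)I_{j+1}^\Omega$. The error is $O(L^{-3}r_j)$ in the neutral part and $O(\mu L^{-3}r_j')$ in the charged part.

There are only $CL$ other blocks, and only $CL$ small polymers if $|U|\ge2$. Each costs $O(L^{-2}r_j)$ and $O(\mu L^{-2}r_j')$ respectively. Finally, $\Psi(K^{(0)},K)$ is neutral. So Lemma 7.2 gives
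$$r_{j+1}\le\frac CLr_j+C_L\kappa_j^2,\qquad r_{j+1}'\le\frac{C\mu}Lr_j'+C_L\kappa_j\big(|y_j|\mu^j+r_j'\big). \tag{8.2}$$

*Step 2. Choice of $s$.* Take $L$ so large that $C/L\le\gamma/2$. Suppose $|\sigma_i|\le\tilde z\gamma^i$ for all $i\le j$. For small $z$, induction in (8.1) and (8.2) gives, for $i\le j$,
$$r_i\le C_Lz^2\gamma^i,\qquad r_i'\le C_Lz^2\mu^i\gamma^i,\qquad|\sigma_{i+1}-\sigma_i|+|y_{i+1}-y_i|\le C_Lz^2\gamma^i . \tag{8.3}$$
In particular, if $|\sigma_j|=\tilde z\gamma^j$, then $|\sigma_{j+1}|>\tilde z\gamma^{j+1}$ and the sign is unchanged.

Each $\sigma_j$ is continuous in $s$, being given by finitely many Gaussian integrals over bounded sets. Hence the set of $s$ for which the first violation of $|\sigma_j|\le\tilde z\gamma^j$ has a given sign is open in $[-4\tilde z,4\tilde z]$. The two sets are disjoint and each contains an endpoint. So some $s$ has no violation.

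For this $s$, (8.3) holds for all $i$, and $\sigma_i\to0$. Thus $|\sigma_j|\le C_Lz^2\gamma^j$, and $y_j$ converges to some $y$ with $|y_j-y|\le C_Lz^2\gamma^j$. This proves the estimates.

*Step 3. The second order.* Fix $j$ and a $j$-block $B$. By Step 2, the Laplacian at $v=0$ of $v\mapsto K_j^{(0)}(B,v\cdot x)$, divided by the area of $B$, is at most $C_Lz^2\gamma^j$ in modulus. Expanding the definition of $Z_j$ at fixed $j$, the same quantity equals
$$2s-\frac{\tilde z^2}{\operatorname{area}B}\iint_{B\times B,\ |x-x'|>1}|x-x'|^2e^{\mathcal C_j(x,x')-\mathcal C_j(0,0)}\,dx\,dx'+o(z^2),$$
where $\mathcal C_j$ may be evaluated at $s=0$. For $|x|>1$ and $s=0$, Section 5.2 gives
$$\mathcal C_j(0,0)-\mathcal C_j(0,x)=2\pi\beta\log|x|-bk_*+O(|x|^2/\ell_j^2).$$
Let $z\to0$ and then $j\to\infty$. By dominated convergence,
$$\frac{2s}{z^2}\to\int_{|x|>1}|x|^{2-2\pi\beta}\,dx=\frac{\pi}{\pi\beta-2}.\qquad∎$$

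We fix this $s$ from now on. Since $1/\beta_*=1/\beta+4\pi^2s$, the first formula in (2.2) follows, and $\beta_*<\beta$ for small $z$.

## 9. The flow on the surface

For $q\ge1$, let $I_j^{(\pm q)}$ be the Möbius transform, on $j$-polymers of $M$, of
$$X\longmapsto\frac{y^q}{q!}\,\mathbb E\Big(\int_Xe^{\pm i(\varphi+\zeta_{\le j})}\Big)^q .$$
These families describe a gas in which all vortices have the same sign. They vanish for $|X|>q$, and $\|I_j^{(\pm1)}\|_A\le C\mu^j$.

### 9.1. Comparison with the plane

**Lemma 9.1.** *There is $\vartheta\in(0,1)$, depending only on $\beta$, such that for small $\varepsilon$ and $j<j_1:=\lfloor\vartheta J\rfloor$,*
$$[K_j]\le C_Lz\gamma^j,\qquad\big[K_j^{\ge1}-I_j^{(1)}-I_j^{(-1)}\big]\le C_L\mu^j\gamma^j .$$

*Proof.* Let $X$ be small, $x\in X$, and let $Y\subset X$ be a polymer. Use $\exp_x^{-1}$ to identify $Y$ with a regular set $\Omega$. Let $\varphi$ be an affine field as in the definition of $[\,\cdot\,]$, and put $\ell=\ell_{j+1}\le\varepsilon^{-\vartheta}$. We claim that for $i\in\{j,j+1\}$,
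$$Z_i^M(Y,\varphi)=Z_i^{\mathbb R^2}(\Omega,\varphi)\big(1+O_S(\varepsilon^{1/2}\ell^{k_1})\big) \tag{9.1}$$
with an absolute exponent $k_1$, provided $\vartheta\le1/(4k_1)$. All exponents of $\ell$ below are absolute.

View the two fields $\zeta_{\le i}$ as Gaussian vectors $\zeta^M,\zeta^{\mathbb R^2}$ in $H^3$ of a disc of radius $C\ell$ containing $\Omega$. On a disc of this order the metric is Euclidean up to $O_S(\varepsilon^2\ell^2)$. By Lemma 5.1(3), the covariance operators $\Sigma,\Sigma'$ differ by $O_S(\varepsilon^2\ell^{O(1)})$ in trace norm.

The Powers–Størmer inequality [PS] states that $\|\sqrt\Sigma-\sqrt{\Sigma'}\|_{HS}^2\le\|\Sigma-\Sigma'\|_{\rm tr}$. Applying both square roots to one white noise, we obtain a coupling with
$$\mathbb E\|\zeta^M-\zeta^{\mathbb R^2}\|_{H^3}^2\le C_S\varepsilon^2\ell^{O(1)}.$$
By Gaussian concentration, outside an event of probability $C\exp(-c\varepsilon^{-1/2}\ell^4)$, both fields are $O_S(\varepsilon^{-1/4}\ell^{O(1)})$ in $C^1$, and their difference is $O_S(\varepsilon^{3/4}\ell^{O(1)})$.

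There, by (5.4), the two values of $\log Z_0$ differ by $O_S(\varepsilon^{1/2}\ell^{O(1)})$. This includes the changes in the area element, in $z(x)$, and in the hard core.

The exceptional event is negligible by the Cauchy–Schwarz inequality. Indeed $Z_0>0$, and $\mathbb EZ_0\ge e^{-C\ell^2}$ by Jensen's inequality. Also $\mathbb EZ_0^2\le e^{C\ell^2}$, by (5.4), the bound $\xi^2\mathcal C\le2b$ and the smallness of $s$. This proves (9.1).

Take $\vartheta=1/(4k_1+8\pi\beta)$. For small $\varepsilon$, the error in (9.1) is at most $z\mu^j\gamma^j$. Now
$$\mathbb EK_j(X,\varphi+\zeta_{j+1})=\sum_{Y\subset X}(-1)^{|X|-|Y|}\frac{Z_{j+1}^M(Y,\varphi)}{Z_j^M(Y,0)} .$$
Each $\Omega$ is covered by boundedly many squares of scale $j$. By Proposition 8.1, the corresponding planar ratio is $1+O(C_Lz\gamma^j)$, and its charged part is
$$ye^{-\mathcal C_{j+1}(0,0)/2}\int_\Omega2\cos\varphi+O(C_L\mu^j\gamma^j).$$
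By Lemma 5.1(3), the main term agrees within the same error with its counterpart on $M$. Taking the alternating sum proves both estimates. ∎

### 9.2. All scales

Let $C_2=4C_1+4$. Neither $C_2$ nor $\vartheta$ depends on $L$, so we may require $L^{\nu\vartheta}>C_2$. Put
$$t_j=\gamma^j\quad(j\le j_1),\qquad t_j=\gamma^{j_1}C_2^{\,j-j_1}\quad(j_1\le j\le J).$$
Then $t_{j+1}\ge\gamma t_j$ and $\mu^j\le t_j\le\max\{\gamma^j,t_J\}$. By the choice of $L$, $t_J\to0$ as $\varepsilon\to0$.

**Lemma 9.2.** *For each $A=2^iA_0$ there is $j_A$, independent of $\varepsilon$, such that $\|K_j\|_A\le C_St_j$ for $j_A\le j\le J$ and small $\varepsilon$.*

*Proof.* First let $A=A_0$. By (7.5), $\|K_0\|\le Cz$. Lemma 7.2, Corollary 7.4 and Lemma 9.1 give
$$\|K_{j+1}\|\le\begin{cases}3C_1L^{-1}\|K_j\|+C_Lz\gamma^j+C_L\|K_j\|^2,&j<j_1,\\[2pt] 3C_1\|K_j\|+C_L\|K_j\|^2,&j\ge j_1.\end{cases}$$
For $z<z_0$, induction yields $\|K_j\|_{A_0}\le C_Lzt_j$.

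By Lemma 7.2 and the Schwarz lemma, $\|K_{j+1}\|_{2A}\le A^{1+2m_0}\|K_j\|_A$ whenever the right side is less than $1$. So the statement for $A$ implies the statement for $2A$. ∎

No further smallness of $z$ is used in the proof of Theorem 2.1. This is why $z_0$ does not depend on $n$.

### 9.3. The charged sectors

**Proposition 9.3.** *Let $n\ge1$, and fix $A=2^iA_0$ with $4^{L^2}/A\le L^{-2}\mu^n$. There is $j_*$, independent of $\varepsilon$, such that for small $\varepsilon$, $1\le q\le n$ and $j_*\le j\le J$,*
$$\|I_j^{(\pm q)}\|_A\le C_S\mu^{qj},\qquad\big\|K_j^{\ge q}-I_j^{(q)}-I_j^{(-q)}\big\|_A\le C_S\,\mu^{qj}t_j .$$

*Proof.* We argue by induction on $q$, increasing $j_*\ge j_A$ at each stage so that $t_j$ is as small as needed for $j\ge j_*$. At the fixed scale $j_*$ all the norms are bounded uniformly in $\varepsilon$. So it is enough to propagate the bounds in $j$.

*Step 1. The gas with one sign.* Consider
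$$F(\tau)=\Psi\Big(\sum_{1\le|l|<q}\tau^{|l|}I_j^{(l)},\,0\Big)^{\ge q}.$$
By the induction hypothesis, $F$ is holomorphic and bounded for $|\tau|\le c_S\mu^{-j}$. Since charges add, it vanishes to order $q$ at $0$. Its coefficient of $\tau^q$ is $\mathcal P_++\mathcal P_-$, where $\mathcal P_\pm$ has charge $\pm q$ and involves only factors of that sign. By Cauchy's estimates,
$$\|\mathcal P_\pm\|\le C_S\mu^{qj},\qquad\|F(1)-\mathcal P_+-\mathcal P_-\|\le C_S\mu^{(q+1)j}.$$

The set function $\mathbb E\exp(y\int_Xe^{\pm i(\varphi+\zeta_{\le j})})$ is multiplicative, and its Möbius transform evolves by $\Psi(\cdot,0)$. Taking the component of charge $\pm q$, we obtain
$$I_{j+1}^{(\pm q)}=\mathcal TI_j^{(\pm q)}+\mathcal P_\pm . \tag{9.2}$$
For $q\ge2$, (7.9) now gives the first bound. For $q=1$ it is already known.

*Step 2. The nonlinear terms.* Consider
$$\widetilde F(\tau)=\Psi\Big(\sum_{|l|<q}\tau^{|l|}K_j^{(l)},\,K_j\Big)^{\ge q}.$$
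It also vanishes to order $q$. For $|\tau|\le c_S\mu^{-j}$, the arguments of $\Psi$ in $F$ and $\widetilde F$ differ by $O_S(t_j)$, by Lemma 9.2 and the induction hypothesis. So $\widetilde F-F=O_S(t_j)$ on this disc. The Schwarz lemma gives
$$\|\widetilde F(1)-F(1)\|\le C_S\mu^{qj}t_j .$$
Restoring $K_j^{\ge q}$ in the first argument of $\Psi$, we find
$$K_{j+1}^{\ge q}=\widetilde F(1)+\mathcal TK_j^{\ge q}+O_S\big(t_j\|K_j^{\ge q}\|\big).$$
Let $D_j=K_j^{\ge q}-I_j^{(q)}-I_j^{(-q)}$. Subtracting (9.2) and using $\mu^j\le t_j$, we get
$$\|D_{j+1}\|\le\|\mathcal TD_j\|+C_St_j\|D_j\|+C_S\mu^{qj}t_j .$$

*Step 3. Contraction.* For $q\ge2$, use (7.9). For $q=1$ and $j<j_1$, use the second bound in (7.8) together with Lemma 9.1. For $q=1$ and $j\ge j_1$, use the first bound in (7.8). In all three cases, for $j\ge j_*$,
$$\|D_{j+1}\|\le\frac12\,\mu^q\,\frac{t_{j+1}}{t_j}\,\|D_j\|+C_S\mu^{qj}t_j .$$
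So $\|D_j\|/(\mu^{qj}t_j)$ stays bounded. ∎

## 10. The free energy. Proof of Theorem 2.1

Passing to the conjugate bundle if necessary, we assume $\chi=n\ge0$. We use the same $r$ and $J$ for $E$ and $\mathcal O$. Put
$$\mathcal R(\varphi)=\frac{Z_0^{(n)}(M,\varphi)}{Z_J(M,0)}-\frac{y^n}{n!}\Big(\int_Me^{i\varphi}\Big)^n .$$

*Step 1. The last scale.* The surface $M$ consists of at most $C_S$ blocks of scale $J$. So $Z_J(M,\varphi)/Z_J(M,0)=\sum_XK_J(X,\varphi)$ is a bounded sum of products over connected components.

Decompose each factor according to its charge, and keep the terms of total charge $n$. By Lemma 9.2 and Proposition 9.3, a product containing a neutral factor, a negative charge or an error term is $O_S(\mu^{nJ}t_J)$. The remaining products of the $I_J^{(q)}$ add up to $\frac{y^n}{n!}\mathbb E(\int_Me^{i(\varphi+\zeta_{\le J})})^n$. Hence, on the strip of $M$,
$$|\mathbb E\mathcal R(\varphi+\zeta_{\le J})|\le C_S\,\mu^{nJ}t_J\,e^{Q_J(M,\operatorname{Re}d\varphi)}. \tag{10.1}$$
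For $n=0$ this follows from Lemma 9.2 alone.

*Step 2. The last integration.* The field $\zeta_{\le J}+\zeta_{J+1}$ has the law of the field $\zeta$ in (6.3) plus an independent constant of bounded variance. Since $\mathcal R$ has charge $n$, this constant only multiplies expectations by a factor bounded above and below.

The shift $\tilde f$ need not lie in the strip, so we remove its part $\Gamma_{J+1}\rho$ by (6.2). This costs a bounded factor. The rest is
$$\tilde f-\Gamma_{J+1}\rho=\Big(\frac{b(1-p)}{\xi^2(1+sbp)}+\mathcal C_J\Big)\rho,$$
where the mean of $\rho$ is discarded. The multiplier is at most $C\ell_J^2$, and $\rho$ has density $\varepsilon^2\kappa/2\pi$ on $M$. So this function has norm at most $Cr^2\|\kappa\|_{H^4}$ in $H^4(S,g)$, and its norm $|\cdot|_{J,M}$ is less than $h$ for small $r$.

For small $r$ we also have $P_J(M,\eta)\le2\|\eta\|^2$ for all harmonic $\eta$. We take $\delta\le1/(64b)$. Then (10.1) and Lemma 7.1 give
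$$|\mathbb E\mathcal R(\zeta+\theta_\eta-i\tilde f)|\le C_S\,t_J\,\varepsilon^{n(\pi\beta_*-2)}\,e^{\|\eta\|^2/4b_*}. \tag{10.2}$$
This is summable against the weights in (6.3), and $t_J\to0$.

*Step 3. The main term.* We have
$$\mathbb E\Big(\int_Me^{i(\zeta+\theta_\eta-i\tilde f)}\Big)^n=\varepsilon^{-2n}\int_{S^n}\exp\Big(-\frac12\sum_{k,l}\mathcal C(a_k,a_l)+\langle\mathbf q,\tilde f+i\theta_\eta\rangle\Big)\,da$$
and
$$\mathcal C-b_*G_p=sbb_*\,\frac{p(1-p)}{\xi^2}\sum_{i\ge0}(-sbp)^i .$$
Apply Lemma 5.1 term by term. The kernel of this difference is uniformly bounded and tends to $0$ at distinct points of $S$. On the diagonal it tends to a constant $c_s=O(s)$ independent of $S$.

By Section 5.2, the kernel $\mathcal C$ is therefore bounded below and tends to $b_*G$ off the diagonal. On the diagonal,
$$\mathcal C(x,x)=b_*\Big(\frac{|\log\varepsilon|}{2\pi}+H(x,x)-k_*\Big)+c_s+o(1).$$
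Put $z_*=ye^{(b_*k_*-c_s)/2}$, so that $z_*=z+O(z^2)$. Insert this and (10.2) into (6.3), and use dominated convergence.

Finally, apply Lemma 6.1 with $\beta_*$ in place of $\beta$. It turns the sum over $\eta$ back into the sum over $\mathcal L(a;d)$, and by (1.1) the exponent becomes $-\beta_*W$. We obtain
$$Z_\varepsilon(E)=\frac{c_\beta\,Z_J(M,0)}{c_{\beta_*}\,\mathcal N}\,\big(z_*\varepsilon^{\pi\beta_*-2}\big)^n\big(\mathcal Z_{\beta_*}(E)+o(1)\big).$$
The first factor is the same for $E$ and for $\mathcal O$. Dividing gives (2.1). ∎

## 11. The unpaired vortices. Proofs of Theorem 2.3 and Corollary 2.4

*Proof of Theorem 2.3.* The currents are coclosed, so it suffices to test against a smooth coclosed form $\alpha$. Apply Theorem 2.1 to $E^{\alpha/\beta}$ and to $E$, which have the same degree, and divide. By (1.2),
$$\mathbb E_\varepsilon e^{\langle\mathbf j_\varepsilon,\alpha\rangle}\longrightarrow\exp\Big(\frac{\beta-\beta_*}{2\beta^2}\|\alpha\|^2\Big)\ \mathbb E_*e^{\frac{\beta_*}\beta\langle\mathbf j_*,\alpha\rangle}.$$
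This is the Laplace transform of the claimed limit, and $\alpha$ is arbitrary. ∎

*Proof of Corollary 2.4.* The values $e^{t^2\Delta}\psi(x)$, $x\in\mathcal N_t$, are finitely many smooth linear statistics of $\mathbf j_\varepsilon$. As $\varepsilon\to0$ they converge in law to $\frac{\beta_*}\beta e^{t^2\Delta}\psi_*(x)+g_t(x)$, where $\psi_*$ is the potential under $\mathbb P_*$. Each $g_t(x)$ is a centered Gaussian with variance
$$\frac{\beta-\beta_*}{\beta^2}\Big(\frac{|\log t|}{2\pi}+O_S(1)\Big).$$
The limit has no atom at the threshold, so $V_{\varepsilon,t}$ converges in law as well.

The set $\mathcal N_t$ has $O_S(t^{-2})$ points. By (2.2), for small $z$ we have $\beta_*/\beta>3/4$, and a union bound gives $\max|g_t|\le\frac18|\log t|$ with probability tending to $1$ as $t\to0$. On the other hand,
$$e^{t^2\Delta}\psi_*(x)=\operatorname{sign}\chi\sum_{k=1}^n\log\frac1{\max\{t,\operatorname{dist}(x,a_k)\}}+O_S(1),$$
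and the $a_k$ are almost surely distinct. So with probability tending to $1$, the limiting set lies within $t^{1/4}$ of $\{a_1,\dots,a_n\}$ and contains a point within $t$ of each $a_k$. ∎
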